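\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand*{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vm}{\varphi_{\min}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Mixing rates of Arnol'd flows]{Sharp mixing rates for Arnol'd flows in every genus}
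\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Typical area-preserving flows on surfaces with saddle loops are mixing on their minimal components, and their correlations are known to decay like some power of $\log t$. We determine the optimal power. On a minimal component of genus $g$ it is $\min\{1,2-2\nu\}$, where $\nu$ is the second Kontsevich--Zorich exponent of the principal stratum, and $\nu=0$ if $g=1$. For Arnol'd's flows on the torus with one saddle, the optimal bound is exactly of order $1/\log t$. The proof adapts a refinement of mixing-via-shearing due to Ravotti, who showed that time-changes of horocycle flows mix at the square of their equidistribution rate. For Arnol'd flows the squaring takes place at the scale $\log t$, and it competes with a term of order $1/\log t$ created near the separatrices.
\end{abstract}

\maketitle

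\section{Introduction}

A closed 1-form on a compact surface with an area form generates an area-preserving flow, called \emph{locally Hamiltonian}. If the zeros of the form are non-degenerate, the surface splits into periodic and minimal components. Arnol'd \cite{Arn} observed that a saddle loop on the boundary of a minimal component delays the orbits on one side of a separatrix twice as much as those on the other side, and conjectured that this asymmetry produces mixing. The conjecture was proved by Sinai and Khanin \cite{SK} on the torus, and by Ulcigrai \cite{Ulc} and Ravotti \cite{Rav1} in higher genus. We refer to these flows as \emph{Arnol'd flows}.

The problem of finding the rate of mixing of flows on surfaces goes back to Kochergin, see the introduction of \cite{FFK}. Ravotti \cite{Rav1} proved that the correlations of typical Arnol'd flows are $O((\log t)^{-\sigma})$ for some $\sigma\in(0,1)$. For flows with a single saddle loop and indicators of rectangles, every $\sigma<1/4$ is known to be allowed; see the account by Lorenzo-Laguno \cite{LL}, who recently proved for these flows a lower bound of order $1/\log t$ along a sequence of times. To our knowledge, the optimal exponent has not been determined in any genus.

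A similar gap for time-changes of horocycle flows was closed by Ravotti in \cite{Rav2}. The classical shearing argument bounds a correlation by the ergodic averages of \emph{one} of the two observables \cite{FoU}. Ravotti integrates by parts along the sheared direction to express the correlation through ergodic integrals, and then extracts a second cancellation from the other observable. The resulting rate is the square of the equidistribution rate, and it is sharp.

Here we carry this idea over to Arnol'd flows. A transverse segment that is not cut before time $t$ has length about $1/t$, and is stretched to length about $\log t$. Ergodic averages over orbits of that length have size about $(\log t)^{\nu-1}$, so one may hope for the rate $(\log t)^{2\nu-2}$. We show that this is correct, unless it is dominated by a term of order $1/\log t$ that comes from the ends of the segments. The second cancellation in \cite{Rav2} rests on an expansion of ergodic integrals given by the representation theory of $\mathrm{SL}_2(\R)$. We obtain it instead from an $L^2$ form of the shearing estimate, applied to each dyadic band of frequencies of the flow.

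\medskip

We work with the representation of a minimal component as a special flow. Let $\pi$ be an irreducible permutation of $d\geq2$ symbols. Let $T$ be the interval exchange of $I=[0,1)$ with permutation $\pi$, length vector $\lambda$, and exchanged intervals $I_j=[a_j,a_{j+1})$. We denote by $\nu\in[0,1)$ the second Kontsevich--Zorich exponent of the Rauzy class of $\pi$, with the convention that $\nu=0$ in genus one. In higher genus, $\nu>0$ by \cite{For}.

An \emph{asymmetric logarithmic roof} is a function $\vp$ on $I$, of class $C^2$ in the interior of each $I_j$, such that $\vm:=\inf\vp>0$, $\int_I\vp=1$, $\vp''$ is bounded below, the finite limits
\[
C_j^+=\lim_{u\downarrow0}u^2\vp''(a_j+u),\qquad C_j^-=\lim_{u\downarrow0}u^2\vp''(a_{j+1}-u)
\]
exist, and $\Delta:=\sum_jC_j^--\sum_jC_j^+\neq0$. The roof is \emph{non-degenerate} if all the $C_j^\pm$ are positive, except possibly at one of the two left endpoints $0$, $T^{-1}0$ and at one of the two right endpoints $1$, $T^{-1}(1^-)$. Let $\{h_t\}_{t\in\R}$ be the special flow over $T$ on $X=\{(x,s):x\in I,\ 0\leq s<\vp(x)\}$. It preserves the Lebesgue measure $\mu$. We write
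\[
\cC_t(f,g)=\langle f\circ h_t,g\rangle-\mu(f)\overline{\mu(g)},\qquad
A_Rf=\frac1R\int_0^Rf\circ h_r\diff r,\qquad
\psi_f(x)=\int_0^{\vp(x)}f(x,s)\diff s.
\]
Functions on $X$ are extended by zero to $\R^2$. For $\gamma\in(0,1)$, we set
\[
\|f\|_\gamma=\|f\|_\infty+\sup_{v\in\R^2\setminus\{0\}}|v|^{-\gamma}\|f(\cdot+v)-f\|_{L^1(\R^2)}.
\]
Let $\rho(x)$ be the distance from $x$ to $\{a_1,\dots,a_{d+1}\}$. We call $f$ \emph{admissible} if $\|f\|_\gamma<\infty$ for some $\gamma$ and the total variation of $\psi_f\one_{\{\rho\geq r\}}$ is $O(|\log r|)$ as $r\to0$. Indicators of rectangles are admissible, and so are $C^1$ functions on the surface (see \S\ref{sec:flows}). A \emph{test function} is a real $C^\infty$ function with compact support in $(0,1)\times(0,\vm)$.

The general upper bound mentioned above reads as follows. ``Almost every flow'' refers to the Katok fundamental class, that is, to the Lebesgue measure on the relative periods of the 1-form.

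\begin{theorem}[\cite{Rav1}]\label{thm:old}
Among the locally Hamiltonian flows with non-degenerate fixed points and saddle loops homologous to zero, there is an open and dense set $\mathcal U$ with the following property. For almost every flow in $\mathcal U$, each minimal component is a special flow under an asymmetric logarithmic roof, and there is $\sigma\in(0,1)$ such that $\cC_t(f,g)=O((\log t)^{-\sigma})$ for all $C^1$ observables supported away from the fixed points.
\end{theorem}

Our main result gives upper and lower bounds with the same exponent.

\begin{theorem}\label{thm:main}
For every irreducible $\pi$, for almost every $\lambda$, and for every asymmetric logarithmic roof, the following holds.
\begin{itemize}
\item[(a)] For all admissible $f,g$ and all $\eps>0$, there is $C>0$ such that, for $t\geq16$,
\[
|\cC_t(f,g)|\leq
\begin{cases}
C\,\dfrac{\log\log t}{\log t}&\text{if }\nu<1/2,\\[2mm]
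C\,(\log t)^{-2(1-\nu)+\eps}&\text{if }\nu\geq1/2.
\end{cases}
\]
\item[(b)] If $\nu>0$, there is a test function $f$ such that, for every $\eps>0$,
\[
\limsup_{t\to\infty}\,(\log t)^{2(1-\nu)+\eps}\,|\cC_t(f,f)|=\infty.
\]
\item[(c)] If the roof is non-degenerate, there is a test function $f$ such that
\[
\limsup_{t\to\infty}\,(\log t)\,|\cC_t(f,f)|>0.
\]
\end{itemize}
\end{theorem}

For $g\geq2$, let $\nu_g$ be the second exponent of the principal stratum in genus $g$, and let $\nu_1=0$. Set
\[
\kappa_g=\min\{1,\,2-2\nu_g\}.
\]

\begin{corollary}\label{cor:surface}
For almost every flow in $\mathcal U$ on a closed surface $S$, on every minimal component of genus $g$, we have
\[
\limsup_{t\to\infty}\frac{\log|\cC_t(f_1,f_2)|}{\log\log t}\leq-\kappa_g\qquad\text{for all }f_1,f_2\in C^1(S).
\]
Equality holds when $f_1=f_2$ belongs to a dense $G_\delta$ subset of $C^\infty(S,\R)$.
\end{corollary}

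Since $\nu_2=1/2$ by \cite{Bai}, we have $\kappa_1=\kappa_2=1$. The numerical value $\nu_3\approx0.55$ from \cite{KZ} gives $\k\!\!\!\phantom{}$%
$\kappa_3\approx0.90$. Theorem~\ref{thm:main} determines the exponent, but in general it leaves a factor $\log\log t$, or $(\log t)^{o(1)}$, between the two bounds. For Arnol'd's original example we remove this factor.

\begin{theorem}\label{thm:torus}
For almost every $\alpha$, the following holds. Let $T$ be the rotation by $\alpha$, and let $\vp\in C^2((0,1))$ be an asymmetric logarithmic roof whose constants at $0$ and at $1$ are positive. Then $\limsup_{t\to\infty}(\log t)|\cC_t(f,g)|$ is finite for all admissible $f,g$, and it is positive for some test function $f=g$.
\end{theorem}

The upper bounds come from an inequality that holds for a larger class of observables and displays the two cancellations.

\begin{theorem}\label{thm:square}
In the setting of Theorem~\ref{thm:main}, for every $\gamma\in(0,1)$ there are $C,\delta>0$ such that, for all $f,g$ of zero average and all $t\geq16$,
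\[
|\cC_t(f,g)|\leq\frac C{\log t}\Bigg(\|f\|_2\|g\|_2\log\log t+\sum_{1\leq2^k\leq\log t}2^k\|A_{2^k}f\|_2\|A_{2^k}g\|_2\Bigg)+Ct^{-\delta}\|f\|_\gamma\|g\|_\gamma.
\]
\end{theorem}

\medskip

\paragraph{\textbf{Notation}}
The following conventions are used throughout.
\begin{itemize}
\item We write $A\ll B$ if $A\leq CB$, and $A\asymp B$ if $A\ll B\ll A$. Constants may depend on $T$, $\vp$, $\gamma$ and $\eps$. The same is true of the positive exponent $\delta$, whose value may decrease at each occurrence.
\item $|Y|$ is the Lebesgue measure of $Y\subset I$, and $N$ is always a sufficiently large integer.
\item $S_n\psi$ is the Birkhoff sum of $\psi$ under $T$, for $n\in\Z$. We put $\vp_n=S_n\vp$ and $\rho_N(x)=\min_{0\leq k<N}\rho(T^kx)$.
\item The spectral measure $\sigma_f$ is defined by $\langle f\circ h_t,f\rangle=\int e^{i\xi t}\diff\sigma_f(\xi)$.
\end{itemize}

\section{Preliminaries}

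\subsection{Special flows and observables}\label{sec:flows}

Integrating $\vp''$ gives, as $u\downarrow0$,
\begin{equation}\label{eq:der}
\vp'(a_j+u)=-\frac{C_j^++o(1)}u,\qquad \vp'(a_{j+1}-u)=\frac{C_j^-+o(1)}u.
\end{equation}
We will also use the bounds
\begin{equation}\label{eq:roof}
\vp\ll|\log\rho|,\qquad|\vp'|\ll\rho^{-1},\qquad|\vp''|\ll\rho^{-2},\qquad\Var(\vp\one_{\{\rho\geq r\}})\ll|\log r|\quad(r<1/2).
\end{equation}
In particular, $\vp\in L^p(I)$ for all $p<\infty$, and the points of $X$ within distance $\eta$ of $\partial X$ have measure $\ll\eta|\log\eta|$. Hence constants are admissible.

We recall how locally Hamiltonian flows fit this setting; see \cite{Rav1,FrU} for details. In a minimal component of a typical flow, take a transverse segment whose endpoints are joined to saddles by arcs of separatrices that do not meet the segment again. Parametrize it by the 1-form. After rescaling, the flow is a special flow over an interval exchange with a logarithmic roof, and any property that holds for almost every $\lambda$ holds for almost every flow. Each passage near a saddle contributes a positive amount to the corresponding $C_j^\pm$. With this choice of segment the roof is therefore non-degenerate. Collapsing the boundary loops gives a surface with $2g-2$ simple zeros and some marked points. Marked points only add zero exponents, so $\nu=\nu_g$.

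Test functions are smooth on $S$. Conversely, let $f\in C^1(S)$. Its derivatives in the coordinates $(x,s)$ are $O(e^{Cs})$, while the measure of $\{s>s_0\}$ decays exponentially in $s_0$. Thus $\|f\|_\gamma<\infty$ for some $\gamma$. In Morse coordinates near a saddle, the 1-form is $\diff(uv)$ and the area form is $\varrho\diff u\wedge\diff v$. A passage along $\{uv=x\}$ through the box $[0,c]^2$ contributes $\int_{x/c}^c(f\varrho)(u,x/u)\diff u/u$ to $\psi_f$, and the derivative of this in $x$ is $O(1/x)$. Therefore $\psi_f'=O(\rho^{-1})$, and $f$ is admissible.

\smallskip

Let $\cL$ be the space of bounded Lipschitz functions on $\R^2$ that vanish outside $X$, with norm $\|f\|_\cL=\|f\|_\infty+\operatorname{Lip}f$. If we remove the $\eta$-neighbourhood of $\partial X$ from the support of $f$ and mollify at scale $\eta$, we obtain $f_\eta\in\cL$ with
\begin{equation}\label{eq:approx}
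\|f_\eta\|_\infty\leq\|f\|_\infty,\qquad\|f_\eta\|_\cL\ll\eta^{-1}\|f\|_\gamma,\qquad\|f-f_\eta\|_2\ll\eta^{\gamma/2}\|f\|_\gamma.
\end{equation}
For $s\in\R$, we put $\widetilde f(x,s)=f(h_s(x,0))$. Then
\begin{equation}\label{eq:lift}
\widetilde f(x,s)=\sum_{n\in\Z}f(T^nx,s-\vp_n(x))=\widetilde f(T^Nx,s-\vp_N(x)).
\end{equation}

\begin{lemma}\label{lem:freeze}
Let $1\leq M\leq N/4$. There is a set $E(M,N)\subset\{\rho\geq2/N\}$, whose complement in $I$ has measure $\ll\sqrt{M/N}\log N$, with the following property. If $x\in E(M,N)$, $|x'-x|\leq1/N$, $f\in\cL$ and $|s|\leq M$, then
\[
|\vp(x)-\vp(x')|\ll\sqrt{M/N},\qquad|\widetilde f(x,s)-\widetilde f(x',s)|\ll\|f\|_\cL\sqrt{M/N}.
\]
\end{lemma}

\begin{proof}
Let $n_0=M/\vm+1$, and let $E(M,N)$ be the set where $\sum_{|k|\leq n_0}\rho(T^kx)^{-1}\leq\sqrt{MN}$. Outside a set of measure $\ll M/N$, every term of this sum is at most $N$. On the remaining set the sum has integral $\ll M\log N$, so Markov's inequality gives the bound on the measure.

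If $x\in E(M,N)$, then $\rho(T^kx)\geq2/N$ for $|k|\leq n_0$. Hence, for $|n|\leq n_0$, we have $T^nx'-T^nx=x'-x$ and, by \eqref{eq:roof}, $|\vp_n(x)-\vp_n(x')|\ll\sqrt{M/N}$. For each of $x$ and $x'$, the sum in \eqref{eq:lift} has at most one non-zero term, and its index satisfies $|n|\leq n_0$. The claim follows.
\end{proof}

\subsection{Renormalization and ergodic integrals}

All the Diophantine properties of $T$ that we need are derived from one result on Rauzy--Veech induction.

\begin{theorem}[{\cite[Section 4]{AGY}}]\label{thm:AGY}
Every Rauzy diagram contains a loop $\mathfrak p$, whose matrix $B_*$ has positive entries, with the following property. Let $\Xi$ be the projective image under $B_*$ of the open simplex of length vectors. There is an acceleration $\cR\colon\Xi\to\Xi$ of the normalized Rauzy--Veech induction, defined almost everywhere, such that:
\begin{itemize}
\item[(a)] $\cR$ has countably many branches, each onto $\Xi$, and the inverse of each branch is the projective action of the matrix $B$ of a loop that begins and ends with $\mathfrak p$;
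\item[(b)] the cylinders of depth $k$ have diameter $\ll\vartheta^k$ for some $\vartheta<1$, and the Jacobian of $\cR^k$ has uniformly bounded distortion on them;
\item[(c)] $\cR$ preserves an ergodic probability measure $\PP$ whose density is bounded away from $0$ and $\infty$, and $\int\|B\|^c\diff\PP<\infty$ for some $c>0$.
\end{itemize}
\end{theorem}

For almost every $\lambda$, the Rauzy path of $T$ contains two consecutive copies of $\mathfrak p$. We call $T$ the map of level $0$, and the induced map between these two copies the map of level $1$. Each further level is obtained by one step of $\cR$. The map of level $l$ is the first return of $T$ to an interval of length $1/q_l$. It exchanges intervals $I_j^{(l)}$ with lengths $\lambda_j^{(l)}$ and return times $H_j^{(l)}$. The \emph{floors} $T^kI_j^{(l)}$, $0\leq k<H_j^{(l)}$, form the $j$-th \emph{tower} of level $l$. The floors of one level partition $I$, and each lies in one of the intervals $I_i$. The transition matrices satisfy $\lambda^{(l)}=B_l\lambda^{(l+1)}$ and $H^{(l+1)}=B_l^{\mathsf T}H^{(l)}$.

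Let $\theta_1>\theta_2\geq\cdots$ be the Lyapunov exponents of the cocycle $B^{\mathsf T}$, so that $\nu=\max\{\theta_2,0\}/\theta_1$. By (a), (c) and the Borel--Cantelli lemma, for almost every $\lambda$ and all $l\geq1$,
\begin{equation}\label{eq:levels}
\lambda_j^{(l)}\asymp q_l^{-1},\qquad H_j^{(l)}\asymp q_l,\qquad q_{l+1}/q_l\ll\|B_l\|\ll l^C,\qquad\log q_l\sim\theta_1l.
\end{equation}

The first part of the next lemma is a standard form of Zorich's theorem \cite{Zor}, proved by the method of \cite{MMY}. The functional $\cD$ in the second part is a version of the invariant distributions of Forni \cite{For} and Bufetov \cite{Buf}. For $x\in I_j^{(l)}$, we let $\psi^{(l)}(x)=S_{H_j^{(l)}}\psi(x)$.

\begin{lemma}\label{lem:dev}
For almost every $\lambda$, the following holds.
\begin{itemize}
\item[(a)] If $\int_I\psi=0$, then $\|S_n\psi\|_\infty\ll n^{\nu+\eps}\Var\psi$ for all $n\geq1$ and $\eps>0$.
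\item[(b)] If $\nu>0$, there is a real $\psi\in C_c^\infty((0,1))$ of zero average such that, for every large $l$, we have $|\psi^{(l)}|\geq q_l^{\nu-o(1)}$ on one of the intervals $I_j^{(l)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Since the floors of a tower are disjoint, $\psi^{(l)}$ oscillates by at most $\Var\psi$ on each $I_j^{(l)}$. If $m_l$ is the vector of its mean values on these intervals, then
\[
m_{l+1}=B_l^{\mathsf T}m_l+e_l,\qquad|e_l|\ll\|B_l\|\Var\psi.
\]
If $\psi$ has zero average, then $m_l\perp\lambda^{(l)}$ and $e_l\perp\lambda^{(l+1)}$. The hyperplane $(\lambda^{(k)})^\perp$ is the Oseledets subspace of the exponents at most $\theta_2$. By Oseledets' theorem, the restriction of $B_{l-1}^{\mathsf T}\cdots B_k^{\mathsf T}$ to it has norm $\ll e^{\theta_2(l-k)+\eps l}$. Summing over $k$ and renaming $\eps$, we get $\|\psi^{(l)}\|_\infty\ll q_l^{\nu+\eps}\Var\psi$. An orbit segment of length $n$ decomposes into complete passages through towers, with $\ll\|B_l\|$ passages for each level $l$ such that $q_l\ll n$. Together with \eqref{eq:levels}, this proves (a).

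For (b), Oseledets' theorem for the dual cocycle gives real vectors $w^{(l)}=B_lw^{(l+1)}$ with $|w^{(l)}|=q_l^{-\nu+o(1)}$. Let $\cD_l(\psi)=m_l\cdot w^{(l)}$. Then $\cD_{l+1}(\psi)-\cD_l(\psi)=e_l\cdot w^{(l+1)}$. Thus $\cD_l$ converges to a functional $\cD$, uniformly on sets where $\Var\psi$ is bounded. On such sets, $\cD$ is continuous for the $L^1$ norm, because each $\cD_l$ is.

If $\psi$ is constant on each $I_j$, then $e_l=0$ and $\cD(\psi)=m_0\cdot w^{(0)}$. As $w^{(0)}$ is not proportional to $\lambda$, there is such a function with zero average and $\cD(\psi)\neq0$. Approximating it in $L^1$ with bounded variation, we find $\psi\in C_c^\infty((0,1))$ with the same two properties. Then $|m_l|\gg|w^{(l)}|^{-1}$ for large $l$, which proves (b).
\end{proof}

We fix $\beta=(1+\nu)/2$. Applying Lemma~\ref{lem:dev}(a) to $\vp\one_{\{\rho\geq N^{-2}\}}$ minus its average, we get
\begin{equation}\label{eq:time}
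|\vp_N(x)-N|\leq N^\beta\qquad\text{whenever }\rho_N(x)\geq N^{-2}.
\end{equation}

\begin{lemma}\label{lem:avg}
Let $f$ be bounded, with $\mu(f)=0$. For every function $\psi$ on $I$ of bounded variation and every $R\geq1$,
\[
\|A_Rf\|_2\ll R^{-1}\|f\|_\infty+R^{\nu-1+\eps}\Var\psi+\|\psi_f-\psi\|_{L^4(I)}.
\]
In particular, if $f$ is admissible, then $\|A_Rf\|_2=O(R^{\nu-1+\eps})$ for every $\eps>0$.
\end{lemma}

\begin{proof}
Let $h_R(x,s)=(T^nx,s')$, so that $n\leq n_0:=\lfloor R/\vm\rfloor+1$. Then
\[
R\,|A_Rf(x,s)|\leq(s+s')\|f\|_\infty+Z(x),\qquad\text{where }Z=\max_{0\leq k\leq n_0}|S_k\psi_f|.
\]
The functions $s$ and $s'$ have the same finite norm in $L^2(\mu)$, and $\int Z^2\diff\mu\leq\|\vp\|_{L^2(I)}\|Z\|_{L^4(I)}^2$. Since $|\int_I\psi|\leq\|\psi_f-\psi\|_{L^4(I)}$, Lemma~\ref{lem:dev}(a) gives
\[
\|Z\|_{L^4(I)}\ll R^{\nu+\eps}\Var\psi+R\|\psi_f-\psi\|_{L^4(I)}.
\]
For the last claim, take $\psi=\psi_f\one_{\{\rho\geq R^{-5}\}}$ and use $|\psi_f|\leq\|f\|_\infty\vp$.
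\end{proof}

\subsection{Shear of horizontal segments}

By \eqref{eq:lift}, the shear after $N$ returns is measured by $\vp_N'$. It is known from \cite{SK,Ulc,Rav1} that $\vp_N'$ is close to $\Delta N\log N$ at most points. We need a nearly optimal bound on the exceptional set. Let
\[
\Lambda_N=\tfrac12|\Delta|N\log N,\qquad\Sigma_N=\{x\in I:\sgn(\Delta)\,\vp_N'(x)<\Lambda_N\}.
\]

\begin{lemma}\label{lem:bad}
We have $|\Sigma_N|\ll\log\log N/\log N$. Moreover, along any sequence of integers $N$ such that $N\asymp q_l$ for some $l=l(N)$, the following holds:
\begin{itemize}
\item[(a)] every orbit segment of length $N$ has $O(1)$ points in each interval of length $1/N$;
\item[(b)] $\rho_N\ll(N\log N)^{-1}$ on $\Sigma_N$, and hence $|\Sigma_N|\ll1/\log N$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a small $\eps>0$. In this proof, the constants in $O(\eps)$ do not depend on $\eps$. Since $B_*$ contracts the Hilbert metric, there is $k_0$ such that every product $P=B_l\cdots B_{l+k_0-1}$ with $l\geq1$ maps the positive cone to a set of Hilbert diameter at most $\eps$. This set contains $\lambda^{(l)}$ and the columns of $P$. Since $\sum_iH_i^{(l)}P_{ij}=H_j^{(l+k_0)}$ and $\sum_iH_i^{(l)}\lambda_i^{(l)}=1$, it follows that
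\[
P_{ij}=(1+O(\eps))\,H_j^{(l+k_0)}\lambda_i^{(l)}.
\]
In other words, a complete passage through a tower of level $l+k_0$ visits each floor $Q$ of level $l$ with frequency $(1+O(\eps))|Q|$.

Let $l$ be maximal such that $\max_jH_j^{(l+k_0)}\leq\eps N$. By \eqref{eq:levels}, there is $C_1=C_1(\eps)$ such that the floors of level $l$ are shorter than $\eps r_N$, where $r_N=(\log N)^{C_1}/N$. Approximate an orbit segment from inside and outside by complete passages, and an interval by unions of floors. This shows that every orbit segment of length $N$ has $(1+O(\eps))N|Q|$ points in each interval $Q$ with $|Q|\geq r_N$. By partial summation, for every fixed small $u_0>0$ and all $x$,
\begin{equation}\label{eq:harm}
\sum_{\substack{0\leq k<N\\ r_N\leq T^kx-a_j\leq u_0}}\frac1{T^kx-a_j}=(1+O(\eps))\,N\log N.
\end{equation}
The same holds on the left of $a_{j+1}$. If $\eps$ is small enough, \eqref{eq:der} now gives
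\[
\big|S_N(\vp'\one_{\{\rho\geq r_N\}})-\Delta N\log N\big|\leq\tfrac14|\Delta|N\log N.
\]
Consequently, the function $Z=S_N(\rho^{-1}\one_{\{\rho<r_N\}})$ satisfies $Z\gg N\log N$ on $\Sigma_N$. The set where $\rho_N<(N\log N)^{-1}$ has measure $\ll1/\log N$. On its complement, $Z$ has integral $\ll N\log\log N$. Markov's inequality proves the first claim.

If $N\asymp q_l$, an orbit segment of length $N$ visits each floor of level $l$ a bounded number of times, and these floors have length $\asymp1/N$. This proves (a). It implies $Z\ll\rho_N^{-1}+N\log\log N$, which proves (b).
\end{proof}

An \emph{$N$-interval} is an interval $J$ of length at most $1/N$ such that each of $J,TJ,\dots,T^{N-1}J$ lies in one exchanged interval. Cutting $I$ at the points $k/N$ and $T^{-k}a_j$, for $0\leq k<N$, gives a partition $\cJ_N$ into at most $(d+1)N$ such intervals. The next lemma is our counterpart of the integration by parts for coboundaries in \cite[Section 5]{Rav2}.

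\begin{lemma}\label{lem:parts}
Every $N$-interval $J$ contains a subinterval $J^0$, possibly empty, such that
\[
J\cap\{|\vp_N'|\leq\Lambda_N/4\}\subset J^0\subset\Sigma_N
\]
and such that, for every $t\in\R$ and every $U\in C^1(\R)$ with $U$ and $U'$ bounded,
\[
\Big|\int_{J\setminus J^0}U'(t-\vp_N(x))\diff x\Big|\ll\frac{\|U\|_\infty}{N\log N}.
\]
\end{lemma}

\begin{proof}
Let $C>0$ be such that $\vp''\geq-C$. The function $w(x)=\vp_N'(x)+CN(x-\inf J)$ is non-decreasing on $J$, and $|w-\vp_N'|\leq C$. Let $J^0=\{x\in J:|w(x)|<\Lambda_N/2\}$. The two inclusions are clear. On each of the at most two components of $J\setminus J^0$, we have $|\vp_N'|\geq|w|/2\geq\Lambda_N/4$, and the variation of $1/\vp_N'$ is at most
\[
\int\frac{4(w'+CN)}{w^2}\diff x\ll\Lambda_N^{-1}.
\]
It remains to write the integrand as $-\frac1{\vp_N'}\frac{\diff}{\diff x}U(t-\vp_N)$ and to integrate by parts.
\end{proof}

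\section{Mixing-via-shearing with two cancellations}

This section contains the proof of Theorem~\ref{thm:main}, apart from three constructions used in the lower bounds. The main step is a shearing estimate in which both observables enter through $L^2$ norms. Their regularity only affects an error term that is a negative power of $t$.

\subsection{Ergodic averages of products}

We first show that most orbits reproduce the correlations at short times.

\begin{lemma}\label{lem:prod}
There is $\delta_1\in(0,1/2)$ such that, for all $f,g\in\cL$ of norm at most $1$ and all $R\geq1$, the function
\[
\cE_R^{f,g}=\sup_{|s|,|s'|\leq R^{\delta_1}}\big|A_R\big(f\circ h_s\cdot\overline{g\circ h_{s'}}\big)-\langle f\circ h_s,g\circ h_{s'}\rangle\big|
\]
satisfies $\|\cE_R^{f,g}\|_1\ll R^{-\delta_1}$.
\end{lemma}

\begin{proof}
We may assume that $R$ is large. Let $K=\lceil R^{(1-\nu)/2}\rceil$. For $|s|\leq\sqrt K/2$, let $u_s=f\circ h_s\cdot\overline g-\langle f\circ h_s,g\rangle$, so that $|\psi_{u_s}|\leq2\vp$. On $E(\sqrt K,K)$ we have $\vp\ll\log K$. By Lemma~\ref{lem:freeze}, if $x$ is in this set and $|x'-x|\leq1/K$, then
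\[
|\psi_{u_s}(x)-\psi_{u_s}(x')|\ll K^{-1/4}\log K.
\]
Let $\psi$ be the conditional expectation of $\psi_{u_s}$ on the partition of $I$ into $K$ equal intervals. Then $\Var\psi\ll K$. H\"older's inequality and $\vp\in L^8(I)$ give
\[
\|\psi_{u_s}-\psi\|_{L^4(I)}\ll K^{-1/4}\log K+|I\setminus E(\sqrt K,K)|^{1/8}.
\]
By Lemma~\ref{lem:avg}, $\|A_Ru_s\|_2\ll R^{-c}$ for some $c>0$.

Let $\delta_1=\min\{c/4,(1-\nu)/8\}$. For each $p\in X$, the function $s\mapsto A_Ru_s(p)$ is $2$-Lipschitz. Using a net of mesh $R^{-c/2}$, we find that $\sup_{|s|\leq2R^{\delta_1}}|A_Ru_s|$ has integral $\ll R^{-c/4}$. The expression in the definition of $\cE_R^{f,g}$ differs from $A_Ru_{s-s'}$ by $O(R^{\delta_1-1})$, and the lemma follows.
\end{proof}

\subsection{The key lemma}

For a complex measure $\omega$ on $\R$, let
\[
\omega*f=\int f\circ h_s\diff\omega(s),\qquad\widehat\omega(\xi)=\int e^{i\xi s}\diff\omega(s),\qquad[\omega]=\int(1+|s|)\diff|\omega|(s).
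\]
The spectral measure of $\omega*f$ is $|\widehat\omega|^2\sigma_f$.

Let $M=N^{(1+\beta)/2}$. We call $x\in I$ \emph{good} if $x$ and $T^Nx$ belong to $E(M,N)$ and $\rho_N(x)\geq N^{-2}$. The points that are not good have measure $\ll N^{-\delta}$. If $x$ is good and $|t-N|\leq N^\beta$, then $|t-\vp_N(x)|\leq2N^\beta$ by \eqref{eq:time}.

In the following statement, the set $Y$ will be empty for the upper bound, and a nearly periodic tower for the lower bound.

\begin{lemma}\label{lem:key}
Let $|t-N|\leq N^\beta$. Let $Y\subset I$ be a finite union of intervals on which $|T^Nx-x|\leq1/N$ and $|t-\vp_N(x)|\leq(\log N)^2$. Let $\cJ$ be a finite partition of $I\setminus Y$ into $N$-intervals. If $F=\omega*f$ and $G=\omega*g$, then
\begin{multline*}
\Big|\langle F\circ h_t,G\rangle-\int_Y\langle F\circ h_{t-\vp_N(x)},G\rangle\diff x\Big|\\
\leq\|G\|_2\sum_{J\in\cJ}\Big\|\int_JF\circ h_{-\vp_N(x)}\diff x\Big\|_2+O\big(N^{-\delta}[\omega]^2\|f\|_\gamma\|g\|_\gamma\big).
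\end{multline*}
\end{lemma}

\begin{proof}
We normalize $[\omega]=1$. Apart from the error term, both sides are Lipschitz in $(f,g)$ on bounded subsets of $L^2\times L^2$, uniformly in $N$. By \eqref{eq:approx}, with $\eta$ a small negative power of $N$, it suffices to prove the estimate with error $O(N^{-\delta})$ when $\|f\|_\cL,\|g\|_\cL\leq1$.

Let $R=N^\beta$ and $L=R^{\delta_1}/2$. Restricting $\omega$ to $[-L,L]$ changes $F$ and $G$ by at most $1/L$, so we assume that $\omega$ is supported there.

\medskip
\noindent\textbf{Step 1.}
Let $\cK=A_R(F\circ h_t\cdot\overline G)$, whose integral is $\langle F\circ h_t,G\rangle$. Let $X_0=I\times[0,\vm)$ and $v=\vm^{-1}\one_{X_0}-1$. Since $|\cK\circ h_r-\cK|\leq2r/R$, the invariance of $\mu$ gives
\[
\int\cK v\diff\mu=\int\cK\cdot A_{\sqrt R}v\diff\mu+O(R^{-1/2}).
\]
The function $v$ is admissible and has zero average. By Lemma~\ref{lem:avg}, we conclude that
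\begin{equation}\label{eq:strip}
\langle F\circ h_t,G\rangle=\frac1\vm\int_0^{\vm}\int_I\cK(x,s)\diff x\diff s+O(N^{-\delta}).
\end{equation}

\medskip
\noindent\textbf{Step 2.}
Let $x\in Y$ be good. By \eqref{eq:lift} and Lemma~\ref{lem:freeze}, for $0\leq r\leq R+1$,
\[
\widetilde F(x,t+r)=\widetilde F(T^Nx,t+r-\vp_N(x))=\widetilde F(x,t+r-\vp_N(x))+O(N^{-\delta}).
\]
Since $|t-\vp_N(x)|\leq L$, it follows that
\[
\big|\cK(x,s)-\langle F\circ h_{t-\vp_N(x)},G\rangle\big|\leq\cE_R^{f,g}(x,s)+O(N^{-\delta}).
\]
By Lemma~\ref{lem:prod}, the contribution of $Y$ to \eqref{eq:strip} is $\int_Y\langle F\circ h_{t-\vp_N(x)},G\rangle\diff x+O(N^{-\delta})$.

\medskip
\noindent\textbf{Step 3.}
Let $\mathfrak m$ be the measure on $\bigcup_{J\in\cJ}J\times J$ with density $|J|^{-1}$ on $J\times J$. Both its marginals equal the Lebesgue measure on $I\setminus Y$. Let $\ell(x,x')=\vp_N(x)-\vp_N(x')$.

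If $x,x'\in J$ both satisfy $\rho_N\geq N^{-2}$, so do all the points between them. Hence
\[
|\ell(x,x')|\ll V_J:=\int_JS_N\big(\min\{\rho^{-1},N^2\}\big).
\]
We have $\sum_J|J|V_J\leq N^{-1}\sum_JV_J\ll\log N$, and therefore
\begin{equation}\label{eq:lag}
\mathfrak m\{|\ell|>L\}\ll N^{-1}+L^{-1}\log N\ll N^{-\delta}.
\end{equation}

Suppose that $x,x'\in J$, that $x$ is good, and that $|\ell(x,x')|\leq L$. For $0\leq r\leq R+1$, Lemma~\ref{lem:freeze}, applied at $x$ and at $T^Nx$, gives $\widetilde G(x',r)=\widetilde G(x,r)+O(N^{-\delta})$ and
\[
\widetilde F(x',t+r)=\widetilde F(T^Nx,t+r-\vp_N(x'))+O(N^{-\delta})=\widetilde F(x,t+r+\ell(x,x'))+O(N^{-\delta}).
\]
For $x\in J$, define a function on $X$ by
\[
F_x=\frac1{|J|}\int_J\one_{\{|\ell(x,x')|\leq L\}}\,F\circ h_{\ell(x,x')}\diff x'.
\]
Integrating $\cK(x',s)$ with respect to $\mathfrak m$, and using \eqref{eq:lag}, we obtain, for $0\leq s<\vm$,
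\begin{equation}\label{eq:frozen}
\int_{I\setminus Y}\cK(x',s)\diff x'=\int_{I\setminus Y}A_R\big(F_x\circ h_t\cdot\overline G\big)(x,s)\diff x+O(N^{-\delta}).
\end{equation}

Now $F_x=\omega_x*f$ for a measure $\omega_x$ of total variation at most $1$ supported in $[-2L,2L]$. By the Cauchy--Schwarz inequality along the orbit of $p=(x,s)$, the modulus of the integrand on the right of \eqref{eq:frozen} is at most
\[
\big(\|F_x\|_2^2+\cE_R^{f,f}(h_tp)\big)^{1/2}\big(\|G\|_2^2+\cE_R^{g,g}(p)\big)^{1/2}.
\]
By Lemma~\ref{lem:prod} and the invariance of $\mu$, the contribution of $I\setminus Y$ to \eqref{eq:strip} has modulus at most $\|G\|_2\int_{I\setminus Y}\|F_x\|_2\diff x+O(N^{-\delta})$. Finally, composition with $h_{\vp_N(x)}$ is an isometry of $L^2(\mu)$, so
\[
\int_{I\setminus Y}\|F_x\|_2\diff x\leq\sum_{J\in\cJ}\Big\|\int_JF\circ h_{-\vp_N(x')}\diff x'\Big\|_2+\mathfrak m\{|\ell|>L\}.
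\]
Together with \eqref{eq:lag} and Step 2, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
We may assume that $t$ is large. Let $N=\lfloor t\rfloor$, and let $K$ be the largest integer with $2^K\leq\log t$. Take a smooth real dyadic partition of unity $\sum_{k=0}^K\chi_k^2=1$ on $\R$ such that
\[
\chi_k(\xi)=0\ \text{ for }|\xi|\leq2^{-k-1}\text{ and }k<K,\qquad
\chi_k(\xi)=0\ \text{ for }|\xi|\geq2^{-k+1}\text{ and }k\geq1,
\]
and such that $\chi_k=\widehat\omega_k$ with $[\omega_k]\ll2^k$. Let $f_k=\omega_k*f$ and $g_k=\omega_k*g$. Then $\cC_t(f,g)=\sum_k\langle f_k\circ h_t,g_k\rangle$.

Let $k<K$ and $J\in\cJ_N$. Lemma~\ref{lem:parts} with $U(r)=e^{i\xi r}/(i\xi)$ shows that, on the support of $\chi_k$,
\[
\Big|\int_Je^{-i\xi\vp_N(x)}\diff x\Big|\ll|J\cap\Sigma_N|+\frac{2^k}{N\log N}.
\]
By the spectral theorem, $\|\int_Jf_k\circ h_{-\vp_N(x)}\diff x\|_2$ is bounded by this quantity times $\|f_k\|_2$. Lemma~\ref{lem:key}, with $Y=\emptyset$ and $\cJ=\cJ_N$, gives
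\[
|\langle f_k\circ h_t,g_k\rangle|\ll\Big(|\Sigma_N|+\frac{2^k}{\log t}\Big)\|f_k\|_2\|g_k\|_2+t^{-\delta}\|f\|_\gamma\|g\|_\gamma.
\]
For $k=K$, the same bound follows from the Cauchy--Schwarz inequality.

We have $\sum_k\|f_k\|_2\|g_k\|_2\leq\|f\|_2\|g\|_2$. Also, $\|f_k\|_2\ll\|A_{2^k}f\|_2$ for $k\geq1$, because the multiplier of $A_{2^k}$ has modulus at least $\sin1$ on the support of $\chi_k$. Summing over $k$, we get
\begin{equation}\label{eq:square}
|\cC_t(f,g)|\ll\Big(|\Sigma_N|+\frac1{\log t}\Big)\|f\|_2\|g\|_2+\sum_{k=1}^K\frac{2^k}{\log t}\|A_{2^k}f\|_2\|A_{2^k}g\|_2+t^{-\delta}\|f\|_\gamma\|g\|_\gamma.
\end{equation}
The theorem follows from Lemma~\ref{lem:bad}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The lower bounds use three propositions, which hold for almost every $\lambda$ and are proved in Section~\ref{sec:tech}. The first says that, at certain times, the flow is close to the identity up to a shift of order $\log t$ along the orbits.

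\begin{proposition}\label{prop:rigid}
There are $C_0>0$ and arbitrarily large $N$ with the following property. There exist $t$ with $|t-N|\leq N^\beta$ and a finite union of intervals $Y$, with $|Y|\geq9/10$, on which $|T^Nx-x|\leq1/N$ and $|t-\vp_N(x)|\leq C_0\log N$.
\end{proposition}

The second gives an observable with enough mass at low frequencies. For self-similar flows, the behaviour of spectral measures at zero was related to the deviation exponent by Bufetov and Solomyak \cite{BS}.

\begin{proposition}\label{prop:mass}
If $\nu>0$, there is a test function $f$ of zero average such that $\sigma_f([-r,r])=r^{2-2\nu+o(1)}$ as $r\to0$.
\end{proposition}

The third gives times at which many critical values of $\vp_N$ nearly coincide. The role of such thin towers without shear was pointed out in \cite{FFK} for roofs with power singularities.

\begin{proposition}\label{prop:spike}
Assume that the roof is non-degenerate. There are $c>0$, an unbounded sequence of integers $N$ with $|\Sigma_N|\ll1/\log N$, and times $t_N$ with $|t_N-N|\leq N^\beta$, such that the following holds. For every sufficiently small $\tau>0$ and all large $N$ in the sequence, the set
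\[
Y_\tau=\big\{x:\ x,T^Nx\in[\tfrac14,\tfrac34],\quad|t_N-\vp_N(x)|\leq\tau,\quad|\vp_N'(x)|\leq\Lambda_N/4\big\}
\]
has measure at least $c\sqrt\tau/\log N$.
\end{proposition}

\noindent\textbf{Part (a).}
Subtracting constants, we may assume that $f$ and $g$ have zero average. By Lemma~\ref{lem:avg}, the $k$-th term of the sum in Theorem~\ref{thm:square} is $O(2^{k(2\nu-1+\eps)})$ for every $\eps>0$. The sum is therefore bounded if $\nu<1/2$, and it is $O((\log t)^{2\nu-1+\eps})$ otherwise.

\medskip
\noindent\textbf{Part (b).}
Let $f$ be given by Proposition~\ref{prop:mass}, and let $N,t,Y$ be given by Proposition~\ref{prop:rigid}. Fix a real $\chi\in C_c^\infty((-1,1))$ equal to $1$ on $[-1/2,1/2]$. Let $F=\omega*f$, where $\widehat\omega(\xi)=\chi(C_0\xi\log N)$. Then $|\omega|(\R)\ll1$ and $[\omega]\ll\log N$.

For $x\in Y$, we have $\cos(\xi(t-\vp_N(x)))\geq1/2$ on the support of $\sigma_F$. The sum over $J$ in Lemma~\ref{lem:key} is at most $|I\setminus Y|\,\|F\|_2$. Hence
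\[
|\langle F\circ h_t,F\rangle|\geq\Big(\frac9{20}-\frac1{10}\Big)\|F\|_2^2-O(N^{-\delta})\geq(\log N)^{-2(1-\nu)-o(1)}.
\]
On the other hand,
\[
|\langle F\circ h_t,F\rangle|=\Big|\iint\cC_{t+s-s'}(f,f)\diff\omega(s)\diff\overline\omega(s')\Big|\ll\sup_{N/2\leq t'\leq2N}|\cC_{t'}(f,f)|+\frac{\log N}N\|f\|_2^2.
\]
Comparing the two estimates proves (b).

\medskip
\noindent\textbf{Part (c).}
Fix $b\in C_c^\infty((0,1))$ with $0\leq b\leq1$ and $b=1$ on $[1/4,3/4]$. Fix a smooth probability density $\chi$ that is positive exactly on $(-1,1)$. For $0<\tau<\vm/4$, let
\[
\chi_\tau(s)=\tau^{-1}\chi\big((s-\vm/2)/\tau\big),\qquad f(x,s)=b(x)\chi_\tau(s).
\]
Below, constants do not depend on $\tau$ unless this is indicated. By \eqref{eq:lift},
\[
\langle f\circ h_t,f\rangle=\int_Ib(x)\,\Gamma(T^Nx,t-\vp_N(x))\diff x,\qquad\text{where }\Gamma(y,r)=\int\widetilde f(y,s+r)\chi_\tau(s)\diff s.
\]
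The function $\Gamma$ is non-negative. The term $n=0$ in \eqref{eq:lift}, and the fact that return times are $\vm$-separated, give respectively
\begin{equation}\label{eq:Gamma}
\Gamma(y,r)\gg\frac{b(y)}\tau\quad\text{for }|r|\leq\tau,\qquad\int_0^1\Gamma(y,r+r')\diff r'\ll1\quad\text{for all }r.
\end{equation}
Let $U(y,r)=-\int_0^1(1-r')\Gamma(y,r+r')\diff r'$. Then $|U|\ll1$ and $\partial_rU(y,r)=\Gamma(y,r)-\int_0^1\Gamma(y,r+r')\diff r'$. For $N$ and $t=t_N$ as in Proposition~\ref{prop:spike}, we consider
\begin{equation}\label{eq:diff}
\cC_t(f,f)-\int_0^1\cC_{t+r}(f,f)\diff r=\int_Ib(x)\,\partial_rU(T^Nx,t-\vp_N(x))\diff x.
\end{equation}
Let $I^0=\bigcup_{J\in\cJ_N}J^0$, so that $Y_\tau\subset I^0\subset\Sigma_N$. We split the integral between $I^0$ and its complement.

For $J\in\cJ_N$, let $x_J$ be an interior point of $J$ whose orbit avoids the endpoints $a_j$. On $J\setminus J^0$, we replace $b(x)$ with $b(x_J)$ and $T^Nx$ with $T^Nx_J$. By Lemma~\ref{lem:freeze}, this changes the integrand by $O_\tau(N^{-\delta})$ at good points, and the other points contribute $O_\tau(N^{-\delta})$ in total. Lemma~\ref{lem:parts} then shows that the integral over $I\setminus I^0$ is $O(1/\log N)+O_\tau(N^{-\delta})$.

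On $I^0$ we use positivity. By \eqref{eq:Gamma}, the integral over $I^0$ is at least $c'\tau^{-1}|Y_\tau|-O(|\Sigma_N|)$, with $c'>0$. Altogether, \eqref{eq:diff} is at least
\[
\frac{cc'\tau^{-1/2}-C}{\log N}-O_\tau(N^{-\delta}).
\]
We fix $\tau$ so small that the numerator exceeds $3$. For all large $N$ in the sequence, there is then $t'\in[t_N,t_N+1]$ with $|\cC_{t'}(f,f)|\geq1/\log N$. This proves (c). \qed

\begin{proof}[Proof of Corollary~\ref{cor:surface}]
By \S\ref{sec:flows} and Theorem~\ref{thm:main}, the inequality holds, and equality holds for some $f_0\in C^\infty(S,\R)$. The set of functions for which equality holds is
\[
\bigcap_{n\geq16}\ \bigcup_{t>n}\big\{f:|\cC_t(f,f)|>(\log t)^{-\kappa_g-1/n}\big\},
\]
which is a $G_\delta$. For any $f$, the quantity $\cC_t(f+zf_0,f+zf_0)$ is a quadratic polynomial in $z\in\R$ with leading coefficient $\cC_t(f_0,f_0)$. Equality can thus fail for at most two values of $z$, and the set is dense.
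\end{proof}

\section{Proofs of Propositions~\ref{prop:rigid}, \ref{prop:mass} and \ref{prop:spike}}\label{sec:tech}

The following observation is used twice. Suppose that all the points of an interval $Q$ visit the same exchanged intervals at the times $0,\dots,N-1$, and that $T^Nx=x+\zeta$ on $Q$. If $x$ and $x+\zeta$ belong to $Q$ and $0\leq i<N$, then
\begin{equation}\label{eq:cyc}
T^N(T^ix)=T^ix+\zeta,\qquad\vp_N(T^ix)=\vp_N(x)+\vp_i(x+\zeta)-\vp_i(x).
\end{equation}

\subsection{Proof of Proposition~\ref{prop:rigid}}

We use Veech's rigid towers \cite{Vee}. Starting from level $l$, follow the loop $\mathfrak p$ once. The resulting induced map has lengths $B_*^{-1}\lambda^{(l)}$, and its return times are comparable to each other. Since $\cR$ is ergodic, the normalized vector $B_*^{-1}\lambda^{(l)}$ comes arbitrarily close to a vertex of the simplex. The tower over the longest interval then fills almost all of $I$, and that interval is translated by a small fraction of its length.

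Thus there are arbitrarily large $N$ and towers of height $N$, with base $Q$, such that $N|Q|\geq99/100$ and $T^Nx=x+\zeta$ on $Q$, with $|\zeta|\leq|Q|/100$. Let $Q'$ be the set of points of $Q$ at distance at least $|Q|/50$ from its endpoints, and let $Y=\bigcup_{0\leq i<N}T^iQ'$. Then $|Y|\geq9/10$, and $|T^Nx-x|\leq1/N$ on $Y$ by \eqref{eq:cyc}.

On the interval $Q'\cup(Q'+\zeta)$ we have $\rho_N\geq N^{-2}$. As the floors are disjoint, each $\vp_i$ with $0\leq i\leq N$ oscillates there by at most $\Var(\vp\one_{\{\rho\geq N^{-2}\}})\ll\log N$. Let $t$ be any value of $\vp_N$ on $Q'$. Then \eqref{eq:cyc} gives $|t-\vp_N|\ll\log N$ on $Y$, and \eqref{eq:time} gives $|t-N|\leq N^\beta$. \qed

\subsection{Proof of Proposition~\ref{prop:mass}}

Let $f(x,s)=\psi(x)\chi(s)$, where $\psi$ is given by Lemma~\ref{lem:dev}(b), and $\chi\in C_c^\infty((0,\vm))$ is real with integral $1$. By Lemma~\ref{lem:dev}(a),
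\begin{equation}\label{eq:unif}
\|R\,A_Rf\|_\infty\leq R^{\nu+o(1)},\qquad\text{and hence}\qquad\sigma_f([-r,r])\ll\|A_{1/r}f\|_2^2\leq r^{2-2\nu-o(1)}.
\end{equation}

For the lower bound, fix $\eta\in(0,\nu)$ and write $q=q_l$. Let $Q$ be the middle third of the interval $I_j^{(l)}$ given by Lemma~\ref{lem:dev}(b). The flow time $\vp^{(l)}$ needed to cross the tower oscillates by $O(\log q)$ on $Q$, as in the previous proof. Let $R$ be one of its values on $Q$, so that $q\ll R\ll q\log q$. For $x\in Q$,
\[
|R\,A_Rf(x,0)|=|\psi^{(l)}(x)|+O(\log q)\geq q^{\nu-o(1)}.
\]
By \eqref{eq:unif}, moving the starting point to $h_s(x,0)$, with $0\leq s\leq q^{1-\eta}$, changes this ergodic integral by at most $q^{(1-\eta)\nu+o(1)}$. These starting points are distinct, and they fill a set of measure $\gg q^{-\eta}$. Therefore
\[
q^{2\nu-2-\eta-o(1)}\leq\|A_Rf\|_2^2\leq\sigma_f([-r,r])+\frac4{R^2}\int_{|\xi|>r}\frac{\diff\sigma_f(\xi)}{\xi^2}\qquad\text{for every }r>0.
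\]
By \eqref{eq:unif} and a dyadic decomposition, the last integral is at most $r^{-2\nu-o(1)}$.

Given a small $r$, \eqref{eq:levels} allows us to choose $l$ so that $r=q^{-1+\eta/\nu+o(1)}$. The last term above is then at most $q^{2\nu-2-2\eta+o(1)}$, and we get $\sigma_f([-r,r])\geq q^{2\nu-2-\eta-o(1)}$. Since $\eta$ is arbitrary, the proposition follows. \qed

\subsection{Proof of Proposition~\ref{prop:spike}}

We need orbits that close up more precisely than those of Proposition~\ref{prop:rigid}. The next lemma is a Khinchin-type statement in the spirit of \cite{Mar}.

\begin{lemma}\label{lem:khin}
For almost every $\lambda$, there are $c_0>0$ and an unbounded sequence of integers $N\asymp q_{l(N)}$ with the following property. There is an interval $Q$, with $|Q|\geq2c_0/N$, all of whose points visit the same exchanged intervals at the times $0,\dots,N-1$. Moreover, $T^Nx=x+\zeta$ on $Q$, where $\zeta N\log N\to0$ along the sequence.
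\end{lemma}

\begin{proof}
Pick a rational vector $\lambda^*\in\Xi$. The corresponding interval exchange is periodic. So there are an integer $m$ and a closed interval $Q^*$ that is fixed pointwise by the $m$-th iterate, and whose orbit avoids the endpoints of the exchanged intervals. For $\lambda'$ in a small ball $V\subset\Xi$ around $\lambda^*$, the interval $Q^*$ keeps its itinerary of length $m$. The $m$-th iterate translates it by $w(\lambda')$, where $w$ is linear and $w(\lambda^*)=0$. Since almost every interval exchange is minimal, $w$ does not vanish identically.

For $l\geq2$, let $V_l=\{\lambda'\in V:|w(\lambda')|\leq(l\log l)^{-1}\}$. Then $\PP(V_l)\asymp(l\log l)^{-1}$, and these numbers have infinite sum. By Theorem~\ref{thm:AGY}(b), the cylinders of depth $k$ that meet $V_l$ have total measure $\ll\PP(V_l)+\vartheta^k$. Bounded distortion gives
\[
\PP\big(\cR^{-l}V_l\cap\cR^{-l-k}V_{l+k}\big)\ll\big(\PP(V_l)+\vartheta^k\big)\PP(V_{l+k}).
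\]
By the second moment form of the Borel--Cantelli lemma, $\limsup_l\cR^{-l}V_l$ has positive measure. As the sets $V_l$ decrease, this set is mapped into itself by $\cR$. By ergodicity, it has full measure.

Hence, for almost every $\lambda$, the normalized length vector of level $l+1$ lies in $V_l$ for infinitely many $l$. For such $l$, let $Q=q_{l+1}^{-1}Q^*$, and let $N$ be the sum of the $m$ return times along its itinerary. By \eqref{eq:levels}, $N\asymp q_{l+1}$ and $\log N\asymp l$. Thus $|\zeta|N\log N\ll1/\log l$.
\end{proof}

We work along the sequence of Lemma~\ref{lem:khin}, so that $|\Sigma_N|\ll1/\log N$ by Lemma~\ref{lem:bad}(b). We assume that $\Delta>0$; otherwise we exchange left and right. We enlarge $Q$ to the maximal interval with the same itinerary, and call $y$ its left endpoint.

\medskip
\noindent\textbf{Step 1.}
We claim that there are $0\leq k<N$ and $j$ such that
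\begin{equation}\label{eq:hit}
C_j^+>0,\qquad0\leq T^ky-a_j\leq|\zeta|.
\end{equation}
By maximality, $T^ky$ is the left endpoint of an exchanged interval for some $0\leq k<N$. If the constant at that endpoint is positive, we are done. Otherwise, by non-degeneracy, the endpoint is one of $T^{-1}0$ and $0$, and the constant at the other one is positive. The orbit of $y$ visits these two points at consecutive times, so we are again done unless $y=0$ or $T^Ny=0$. In the first case, $\zeta\geq0$ and $T^{N-1}y=T^{-1}0+\zeta$. In the second case, $T^{N-1}y=T^{-1}0$ and $y=|\zeta|$. In both cases the orbit segment passes within $|\zeta|$ to the right of both points, and \eqref{eq:hit} follows.

\medskip
\noindent\textbf{Step 2.}
We find a critical point of $\vp_N$ in $Q$. Let $u=c_1/(N\log N)$, where $c_1>0$ is a small constant. Note that $\zeta=o(u)$.

Since $\vp''$ is bounded below, $\vp'(x)\leq C/(a_{i+1}-x)$ on each $I_i$. The first $N$ points of the orbit of $y+u$ stay at distance at least $c_0/N$ from the right endpoints of their intervals. By Lemma~\ref{lem:bad}(a), the positive terms of $\vp_N'(y+u)$ sum to $O(N\log N)$, uniformly in $c_1$. By \eqref{eq:hit} and \eqref{eq:der}, one term is at most $-C_j^+/(2u)$. Thus $\vp_N'(y+u)<0$ if $c_1$ is small enough, and we fix such a $c_1$.

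At the point $y+c_0/N$ we have $\rho_N\geq c_0/N$, so $\vp_N'>0$ there by Lemma~\ref{lem:bad}(b). Hence $\vp_N'(x_*)=0$ for some $x_*\in[y+u,y+c_0/N]$. We set $t_N=\vp_N(x_*)$. By \eqref{eq:time}, $|t_N-N|\leq N^\beta$.

\medskip
\noindent\textbf{Step 3.}
If $|x-x_*|\leq u/2$, then $x\in Q$ and $\rho_N(x)\geq u/2$. By \eqref{eq:roof} and Lemma~\ref{lem:bad}(a),
\[
S_N|\vp'|(x)\ll N\log N,\qquad S_N|\vp''|(x)\ll(N\log N)^2.
\]
Fix $\eta\in(0,1/4)$, and let $|x-x_*|\leq\eta u$ and $0\leq i<N$. Taylor's formula at $x_*$, together with \eqref{eq:cyc} and its derivative in $x$, gives
\[
|\vp_N(T^ix)-t_N|\ll\eta^2+o(1),\qquad|\vp_N'(T^ix)|\ll(\eta+o(1))N\log N.
\]
The implied constants do not depend on $\eta$. We take $\eta=c_2\sqrt\tau$ with a small constant $c_2>0$. Then, for large $N$, the interval $T^i[x_*-\eta u,x_*+\eta u]$ is contained in $Y_\tau$ whenever $T^ix_*\in[1/3,2/3]$.

By Lemma~\ref{lem:dev}(a), this happens for at least $N/4$ indices $i$. By Lemma~\ref{lem:bad}(a), these intervals have bounded overlap. We conclude that $|Y_\tau|\gg N\eta u\gg\sqrt\tau/\log N$. \qed

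\section{Flows on the torus with one saddle}

It remains to prove Theorem~\ref{thm:torus}. We regard the rotation as an exchange of two intervals, so that $\nu=0$. Let $C^+$ and $C^-$ be the constants of the roof at $0$ and at $1$. The two constants at $1-\alpha$ vanish, and these are exactly the exceptions allowed for a non-degenerate roof. The lower bound is therefore Theorem~\ref{thm:main}(c).

By \eqref{eq:square} and Lemma~\ref{lem:avg}, the upper bound follows once we show that
\[
|\Sigma_N|\ll\frac1{\log N}\qquad\text{for all large }N.
\]
We assume that $\Delta=C^--C^+>0$, the other case being symmetric. Write
\[
\vp'(x)=v(x)-\frac{C^++C^-}2\,\pi\cot(\pi x).
\]
By \eqref{eq:der}, $v(x)\min\{x,1-x\}$ tends to $\Delta/2$ at both ends of $I$. Hence
\[
v(x)\geq\frac{2\Delta}{5\min\{x,1-x\}}-C.
\]
Close visits to the singularity can now only increase $S_Nv$, so we may discard them. Applying \eqref{eq:harm} on both sides of the singularity, with $\eps$ small, we get $S_Nv\geq\frac34\Delta N\log N$ everywhere. It follows that
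\[
\sum_{k=0}^{N-1}\cot\big(\pi(x+k\alpha)\big)\gg N\log N\qquad\text{for }x\in\Sigma_N.
\]
The left-hand side is the conjugate function of a measure of total mass $N$ on the circle. By Kolmogorov's weak-type inequality \cite{Zyg}, the set where its modulus exceeds $z$ has measure $\ll N/z$. Thus $|\Sigma_N|\ll1/\log N$, and Theorem~\ref{thm:torus} follows. \qed

\end{document}
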